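\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Med}{Med}
\DeclareMathOperator{\dist}{dist}

\title{The Price of an Unknown Covariance\\ for Mean Estimation in General Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study robust mean estimation in an arbitrary norm, assuming only that the covariance exists. For Gaussian data the optimal error is $w/\sqrt n$, where $w$ is the expected norm of a centered Gaussian vector with the same covariance. Lugosi and Mendelson showed that heavy tails do not change this rate in the Euclidean norm, and asked whether the same holds in every norm. We show that it does not: there is a norm on $\R^d$ in which \emph{every} estimator loses a factor of order $d^{1/6}/\log d$. We also determine the correct rate. If the covariance has rank $r$ and the largest standard deviation of a unit functional is $\sigma$, the minimax error in the worst norm is, up to absolute constants,
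\[
\sqrt{\frac{w\sigma}{n}}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4},
\]
with the usual additive terms for the failure probability and for adversarial corruption. Up to the logarithm, this is the \emph{geometric mean} of two other rates: $w/\sqrt n$, which is attainable when the covariance is known, and $\sigma\sqrt{r/n}$, which we show is the best an affine-equivariant estimator can do.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the Euclidean norm, the mean of any distribution with a covariance can be estimated as accurately as if the data were Gaussian, and the estimator need not know the covariance \cite{LM19a}. How far this principle extends is a basic question of heavy-tailed statistics. Chen and Cherapanamjeri \cite{CC23} found one limit. They showed that in the Mahalanobis norm, the natural loss for affine-equivariant estimators, the optimal rate is worse by a factor polynomial in the dimension. That barrier uses a loss which changes with the unknown covariance, and it appears only at high confidence or under corruption. For a norm that is fixed and known, Lugosi and Mendelson \cite{LM19b} asked whether the Gaussian rate is always attainable.

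In this work, we answer their question in the negative and find the rate that takes the place of the Gaussian one. An unknown covariance carries a polynomial price even for a fixed norm, at constant confidence, with no corruption, and for arbitrarily large samples.

Formally, let $\|\cdot\|$ be a norm on $\R^d$ and let $T$ be the unit ball of its dual, so that $\|x\|=\max_{t\in T}\ip{t}{x}$. We draw $n$ independent points from a distribution $D$ with mean $\mu$ and covariance $\Sigma$. An adversary inspects them and may replace up to $\eta n$ of them. We seek an estimate $\wh\mu$ for which $\|\wh\mu-\mu\|$ is small with probability $1-\delta$. The two relevant parameters of the covariance are
\[
\sigma(\Sigma)=\max_{t\in T}\sqrt{t^\top\Sigma t}
\qquad\text{and}\qquad
w(\Sigma)=\E\|G\|,\quad G\sim N(0,\Sigma).
\]
They satisfy $\sqrt{2/\pi}\,\sigma(\Sigma)\le w(\Sigma)\le\sigma(\Sigma)\sqrt{\operatorname{rank}\Sigma}$. For Gaussian data and $\eta=0$, the optimal error is of order
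\begin{equation}\label{eq:gauss}
\frac{w(\Sigma)+\sigma(\Sigma)\sqrt{\log(1/\delta)}}{\sqrt n};
\end{equation}
see \cite{DL22}. The question is whether \eqref{eq:gauss} is attainable for all $D$. The general bounds of \cite{LM19b,DL22} also involve the quantity
\begin{equation}\label{eq:rad}
\mathfrak R_n(D)=\E\Big\|\frac1{\sqrt n}\sum_{i=1}^n(X_i-\mu)\Big\|
\end{equation}
in the role of $w(\Sigma)$. It can exceed $w(\Sigma)$ by a factor of order $\sqrt{d/\log d}$.

For an integer $r\ge1$ and $0<\sigma\le w\le\sigma\sqrt r$, let $\cD(r,\sigma,w)$ be the class of distributions whose covariance has rank at most $r$ and satisfies $\sigma(\Sigma)\le\sigma$ and $w(\Sigma)\le w$. The range of $\Sigma$ is not known to the estimator. Our bounds are expressed through
\[
W=\sqrt{w\sigma}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4}.
\]
We begin with the upper bound.

\begin{theorem}\label{thm:ub}
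There are absolute constants $C_1,C_2$ such that the following holds for every norm. Let $\delta\in(0,1/8]$, $\eta\in[0,1/32]$ and $n\ge C_1(r+\log(1/\delta))$. There is an estimator which, for every $D\in\cD(r,\sigma,w)$ and every $\eta$-corruption of the sample, satisfies with probability at least $1-\delta$
\[
\|\wh\mu-\mu\|\le C_2\left(\frac{W}{\sqrt n}+\sigma\sqrt{\frac{\log(1/\delta)}{n}}+\sigma\sqrt\eta\right).
\]
\end{theorem}

The last two terms are necessary already for distributions on a line \cite{Cat12,DLLO16,LM21}. Our main lower bound shows that the first term is necessary too, including its logarithm, for all values of the parameters.

\begin{theorem}\label{thm:lb}
For every $r\ge2$ and $0<\sigma\le w\le\sigma\sqrt r$ there is a norm on a space of dimension at most $2r^2$ with the following property. For every $n\ge r$ and every estimator $\wh\mu$, some $D\in\cD(r,\sigma,w)$ satisfies
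\[
\Pr_{X\sim D^n}\left\{\|\wh\mu(X)-\mu(D)\|\ge\frac{W}{36\sqrt n}\right\}\ge\frac14 .
\]
\end{theorem}

Taking $w=\sigma$, we see that the Gaussian rate is missed by a factor of order $(r/\log r)^{1/4}$. The gap is also polynomial in the dimension of the ambient space.

\begin{theorem}\label{thm:ambient}
There is an absolute constant $c>0$ such that for all sufficiently large $d$ there is a norm on $\R^d$ with the following property. For every $n\ge d$ and every estimator $\wh\mu$, some distribution $D$ with $w(\Sigma(D))\le1$ satisfies
\[
\Pr_{X\sim D^n}\left\{\|\wh\mu(X)-\mu(D)\|\ge\frac{c\,d^{1/6}}{\log d}\cdot\frac1{\sqrt n}\right\}\ge\frac14 .
\]
\end{theorem}

Two further results locate the cause of the loss. First, it disappears when the covariance is known, even approximately. This is an application of the chaining method of Bartl and Mendelson \cite{BM25}, and we include a proof for completeness.

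\begin{theorem}\label{thm:known}
Fix a norm and a positive semidefinite matrix $\Gamma$ of rank $r\ge1$. Let $\delta\in(0,1/8]$, $\eta=0$ and $n\ge5(r+\log(1/\delta))$. There is an estimator which, for every $D$ with $\Sigma\preceq\Gamma$, satisfies with probability at least $1-\delta$
\[
\|\wh\mu-\mu\|\le C\,\frac{w(\Gamma)+\sigma(\Gamma)\sqrt{\log(1/\delta)}}{\sqrt n},
\]
where $C$ is an absolute constant.
\end{theorem}

Second, the loss is larger for estimators that cannot use the norm. As in \cite{CC23}, an \emph{affine-equivariant} estimator is a function of the multiset of data points that commutes with invertible affine maps.

\begin{theorem}\label{thm:equiv}
Let $n\ge r\ge80$ and $\sigma>0$. For every affine-equivariant estimator $\wh\mu$ on $\R^r$ there is a distribution $D$, all of whose coordinates have variance at most $\sigma^2$, such that
\[
\Pr_{X\sim D^n}\left\{\|\wh\mu(X)-\mu(D)\|_\infty\ge\frac\sigma8\sqrt{\frac rn}\right\}>\frac18 .
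\]
\end{theorem}

The distributions in Theorem~\ref{thm:equiv} have $w(\Sigma)\le\sigma\sqrt{2\log(2r)}$. The bound is tight, since the empirical mean satisfies $\E\|\wh\mu-\mu\|^2\le\sigma^2r/n$ in every norm. Thus, for $\delta=1/8$, $\eta=0$, $n\ge Cr$ and $w\ge\sigma\sqrt{2\log(2r)}$, the minimax errors over $\cD(r,\sigma,w)$ in the worst norm are as follows, up to absolute constants.
\begin{center}
\begin{tabular}{ll}
\hline
Estimators & Minimax error\\
\hline
Given the covariance & $w/\sqrt n$\\
Not given the covariance & $W/\sqrt n$\\
Affine-equivariant & $\sigma\sqrt{r/n}$\\
\hline
\end{tabular}
\end{center}
Apart from the logarithm in $W$, the middle row is the geometric mean of the other two.

The estimator behind Theorem~\ref{thm:ub} is the uniform median of means of \cite{LM19b,DL22}. What is new is the analysis, and the choice of the number of buckets that it dictates. The customary choice, of order $\log(1/\delta)$, is far too small. One needs about $W^2/\sigma^2$ buckets even at constant confidence.

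The lower bounds must overcome a tension. To confuse every estimator we need exponentially many hypotheses, and the norm must contain functionals that separate them. Yet each added functional threatens to raise $w(\Sigma)$. We index both the hypotheses and the functionals by the words of an error-correcting code. The dimension of the code hides the hypothesis, and its distance makes the functionals of other hypotheses nearly invisible to the true covariance.

Two questions remain open. Our bounds match in terms of the rank, but in terms of the ambient dimension they only place the worst-case loss between $d^{1/6}/\log d$ and $(d/\log d)^{1/4}$. Also, we do not give a polynomial-time implementation of the estimator.

\paragraph{Notation.} We write $[n]=\{1,\dots,n\}$, $\|\cdot\|_2$ for the Euclidean norm, and $\dist$ for Euclidean distance. The mean and covariance of $D$ are $\mu(D)$ and $\Sigma(D)$. We only take medians, denoted $\Med$, of an odd number of reals. Logarithms are natural unless a base is shown, and $C,c$ denote positive absolute constants that may change from line to line.

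Section~\ref{sec:related} reviews related work, and Section~\ref{sec:intuition} explains the rate on an example. Section~\ref{sec:alg} defines the estimator. The upper bounds are proved in Section~\ref{sec:ub} and the lower bounds in Section~\ref{sec:lb}. Standard tools are stated in Appendix~\ref{sec:aux}.

\section{Related Work}\label{sec:related}

\paragraph{Heavy-tailed estimation.} Sub-Gaussian estimators on the line are studied in \cite{Cat12,DLLO16}. Lugosi and Mendelson \cite{LM19a} attained \eqref{eq:gauss} in the Euclidean norm, Hopkins \cite{Hop20} did so in polynomial time, and \cite{LM21} gave optimal guarantees under corruption. In the Euclidean norm $\mathfrak R_n(D)=O(w(\Sigma))$, so the distinction studied here does not arise.

\paragraph{General norms.} Lugosi and Mendelson \cite{LM19b} proved \eqref{eq:gauss} with $w(\Sigma)$ replaced by $\max\{w(\Sigma),\mathfrak R_n(D)\}$. Depersin and Lecu\'e \cite{DL22} obtained bounds of this type by convex programming and proved the Gaussian minimax lower bound. The central limit theorem gives $\mathfrak R_n(D)\to w(\Sigma)$ for each fixed $D$, but not uniformly in $D$. The difference is a quantitative form of the classical gap between pregaussian vectors and vectors obeying the central limit theorem in a Banach space \cite[Chapter 10]{LT91}. Bartl and Mendelson \cite{BM25} obtained Gaussian-width bounds for uniform mean estimation by chaining, given access to an approximation of the $L_2$ metric of the distribution. Theorems~\ref{thm:lb} and~\ref{thm:known} show that, under second moments alone, such information changes the optimal rate.

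The closest precedent we know for our lower bound is the local Glivenko--Cantelli problem, in which many Bernoulli means are estimated in the supremum norm \cite{CK23,BV24,CKW24}. There, too, a large collection of rare events produces a non-Gaussian error term, and \cite{CKW24} proves lower bounds for general estimators. In $\ell_\infty^d$, however, the loss is at most $O(\sqrt{\log d})$ once $n\ge C\log d$, by a coordinatewise median of means. We are not aware of an earlier lower bound that is polynomial in the dimension.

\paragraph{Affine-equivariant estimation.} Under second moments, Chen and Cherapanamjeri \cite{CC23} gave an affine-equivariant estimator with Mahalanobis error $O(\sqrt{d\log(1/\delta)/n}+\sqrt{d\eta})$, together with nearly matching lower bounds. Their hard distributions put small masses on basis vectors, and ours start from the same shape. Our proof of Theorem~\ref{thm:equiv} also uses the known observation that equivariance leaves almost no freedom on affinely independent data \cite{Don82,Tyl10}.

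\section{Intuition}\label{sec:intuition}

This section is informal, and the proofs do not depend on it. Let $k\ll r$, and consider the distribution on $\R^r$ that equals $ae_I$ with probability $k/n$, for a uniformly random $I\in[r]$, and equals $0$ otherwise. A sample contains about $k$ spikes. Choose $a$ with $a^2k/n=1$, and measure error in the norm
\[
\|x\|=\max\Big\{\Big|\sum_{i=1}^r x_i\Big|,\ \max_{|S|\le k}\Big|\sum_{i\in S}x_i\Big|\Big\}.
\]
The first functional has variance about $1$. The others are numerous, but each has variance at most $k/r$. Hence $w(\Sigma)\approx1+k\sqrt{\log(r/k)/r}$, which is bounded as long as $k\lesssim\sqrt{r/\log r}$.

The two natural treatments of the spikes fail for opposite reasons. If we \emph{average} them, the estimate is too large on the set $S$ of observed coordinates, by $ak/n=\sqrt{k/n}$. If we \emph{discard} them, the estimate of $\sum_i\mu_i$ is too small by the same amount. For $k\approx\sqrt{r/\log r}$, both miss the Gaussian rate by a factor $(r/\log r)^{1/4}$.

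This example is not yet hard, because there is a third option: spread the observed mass evenly over all $r$ coordinates. That option requires knowing where the \emph{unobserved} spikes lie, which is exactly what the covariance would tell us. We remove it by placing many copies of the example in one space, one on the graph of each polynomial of degree at most $2k$ over a finite field. The observed spikes lie on many graphs, so the estimator cannot tell over which one to spread the mass. Two graphs share at most $2k$ points, so within each copy the norm is essentially the one above.

The same tradeoff governs the median of $K$ bucketed means. A median ignores events that occur fewer than about $K$ times, at a cost of $\sigma\sqrt{K/n}$. In return, it is accurate on $e^K$ functionals at once. By Sudakov's inequality, every functional in $T$ differs from one of $e^K$ fixed functionals by a remainder of standard deviation $O(w/\sqrt K)$. A crude bound over all directions in $r$ dimensions shows that the remainders cost $(w/\sqrt K)\sqrt{r/n}$. The two costs balance at $K\approx(w/\sigma)\sqrt r$, which gives the geometric mean. An intermediate net supplies the logarithm.

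\section{Algorithm}\label{sec:alg}

Throughout, set
\[
\Lambda=\log\frac{er\sigma^2}{w^2},\qquad K_\star=\frac{W^2}{\sigma^2}=\frac w\sigma\sqrt{\frac r\Lambda},\qquad
\phi(y)=\sqrt{\frac{\max\{y,1\}}{\log(e\max\{y,1\})}} .
\]
The function $\phi$ is nondecreasing, and $1\le K_\star\le r$ by Lemma~\ref{lem:param}.

\medskip
\noindent\textbf{Algorithm 1.} The input consists of $n$ points, the norm, and $r$, $w/\sigma$, $\delta$, $\eta$.
\begin{enumerate}
\item Let $K$ be the least odd integer that is at least $\max\{K_\star,\ 128\log(3/\delta),\ 16\eta n\}$.
\item Form $K$ disjoint buckets of $m=\lfloor n/K\rfloor$ consecutive points, with means $Z_1,\dots,Z_K$.
\item Among the minimizers of
\[
\rho(x)=\max_{t\in T}\big|\Med\big(\ip{t}{Z_1},\dots,\ip{t}{Z_K}\big)-\ip tx\big|,
\]
return the one of least Euclidean norm.
\end{enumerate}

\begin{lemma}\label{lem:alg}
If $K\le n$, the output $\wh\mu$ is well defined. Suppose that $x\in\R^d$ and that, for every $t\in T$, more than half of the buckets satisfy $|\ip t{Z_b-x}|\le\Delta$. Then $\|\wh\mu-x\|\le2\Delta$.
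\end{lemma}

\begin{proof}
The function $\rho$ is finite and convex. The triangle inequality gives $\|x-x'\|\le\rho(x)+\rho(x')$ for all $x,x'$. Hence $\rho$ tends to infinity at infinity, and its minimizers form a nonempty compact convex set. The hypothesis implies $\rho(x)\le\Delta$, so $\|\wh\mu-x\|\le\rho(\wh\mu)+\rho(x)\le2\Delta$.
\end{proof}

\section{Theoretical Guarantees}\label{sec:ub}

\subsection{Unknown Covariance -- Proof of Theorem~\ref{thm:ub}}

The main step is the following bound. Unlike those of \cite{LM19b,DL22}, it depends on the distribution only through its covariance.

\begin{lemma}\label{lem:conc}
Let $Z_1,\dots,Z_K$ be independent draws from a distribution in $\cD(r,\sigma,w)$ with mean zero. With probability at least $1-3e^{-K/128}$, for every $t\in T$ at most $3K/8$ indices $b$ satisfy
\[
|\ip t{Z_b}|>C\left(\sigma+\frac w{\sqrt K}\,\phi(r/K)\right).
\]
\end{lemma}

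\begin{proof}
Write the covariance as $BB^\top$, where $B$ has $r'\le r$ linearly independent columns. Then $Z_b=BY_b$ almost surely, where $Y_b\in\R^{r'}$ has mean zero and identity covariance. Let $U=B^\top T$. We have $\|u\|_2\le\sigma$ on $U$, and $\E\max_{u\in U}\ip ug\le w$ for a standard Gaussian vector $g$. It suffices to bound $\ip u{Y_b}$ for $u\in U$.

Put $y=\max\{1,r/K\}$. Call a vector $v$ \emph{$\lambda$-good} if at most $K/8$ indices satisfy $|\ip v{Y_b}|>\lambda\|v\|_2$. We use two facts.

\emph{(a) If $h\ge K$ and $V$ is a fixed set with $|V|\le e^{2h}$, then with probability at least $1-e^{-K}$ every $v\in V$ is $e^{16h/K}$-good.} By Chebyshev's inequality and a union bound over sets of indices, a fixed $v$ fails to be $\lambda$-good with probability at most $2^K\lambda^{-K/4}$. For $\lambda=e^{16h/K}$, summing over $V$ gives at most $2^Ke^{-2h}\le e^{-K}$.

\emph{(b) With probability at least $1-e^{-K/128}$, every $v\in\R^{r'}$ is $64\sqrt y$-good.} This is the Euclidean argument of \cite{LM19a}. Let $\lambda=64\sqrt y$, $\chi(s)=\min\{1,|s|/\lambda\}$, and
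\[
F=\sup_{\|v\|_2=1}\frac1K\sum_{b=1}^K\chi(\ip v{Y_b}).
\]
It suffices to show $F\le1/8$. For a unit vector $v$ we have $\E\chi(\ip v{Y_b})\le1/\lambda$. By Theorem~\ref{thm:emp}, with independent random signs $\epsilon_b$,
\[
\E F\le\frac1\lambda+\frac2{\lambda K}\,\E\Big\|\sum_b\epsilon_bY_b\Big\|_2\le\frac1\lambda+\frac2\lambda\sqrt{\frac rK}\le\frac1{16}.
\]
The concentration bound in the same theorem gives $\Pr\{F>1/8\}\le e^{-K/128}$.

Now let $h=K\max\{1,(\log y)/64\}$. By Theorem~\ref{thm:sudakov}, there are sets $N_1,N_2\subset U$ with $|N_1|\le e^K$ and $|N_2|\le e^h$ that cover $U$ at radii $Cw/\sqrt K$ and $Cw/\sqrt h$, respectively. Apply (a) to $N_1$ with parameter $K$, apply (a) to $N_2-N_1$ with parameter $h$, and apply (b). All three conclusions hold with probability at least $1-3e^{-K/128}$.

Given $u\in U$, let $u_1\in N_1$ and $u_2\in N_2$ be its nearest points, and write
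\[
u=u_1+(u_2-u_1)+(u-u_2).
\]
The three summands have lengths at most $\sigma$, $2Cw/\sqrt K$ and $Cw/\sqrt h$. They are $e^{16}$-good, $e^{16}y^{1/4}$-good and $64\sqrt y$-good, respectively. Outside a set of at most $3K/8$ indices, we therefore have
\[
|\ip u{Y_b}|\le C\left(\sigma+\frac w{\sqrt K}\,y^{1/4}+\frac{w}{\sqrt K}\sqrt{\frac{y}{h/K}}\right).
\]
Since $\log(ey)\le2\sqrt y$, we have $y^{1/4}\le\sqrt2\,\phi(y)$. Since $h/K\ge\log(ey)/65$, the last square root is at most $\sqrt{65}\,\phi(y)$. Finally, $\phi(y)=\phi(r/K)$.
\end{proof}

We now prove Theorem~\ref{thm:ub}. For $C_1$ large enough we have $K\le n$, and hence $m\ge n/(2K)$. Before corruption, the centered bucket means are independent with covariance $\Sigma/m$. Their law therefore lies in $\cD(r,\sigma/\sqrt m,w/\sqrt m)$. By Lemma~\ref{lem:conc}, with probability at least $1-3e^{-K/128}\ge1-\delta$, for every $t\in T$ at most $3K/8$ of them deviate from $\ip t\mu$ by more than
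\[
\Delta=C\left(\sigma\sqrt{\frac Kn}+\frac w{\sqrt n}\,\phi(r/K)\right).
\]
The adversary alters at most $\eta n\le K/16$ buckets, and $3/8+1/16<1/2$. Lemma~\ref{lem:alg} gives $\|\wh\mu-\mu\|\le2\Delta$.

It remains to evaluate $\Delta$. As $K\ge K_\star$, Lemma~\ref{lem:param} gives $w\phi(r/K)\le w\phi(r/K_\star)\le\sqrt2\,W$. As $K\le C(K_\star+\log(1/\delta)+\eta n)$ and $\sigma\sqrt{K_\star}=W$, the theorem follows. \qed

\medskip
Algorithm 1 uses $w$ and $\sigma$ only through their ratio. Running it with $r=d$ and $w/\sigma=1$ requires no knowledge of $D$. At constant confidence and for $\eta=0$, it then has error $O\big(w(\Sigma)(d/\log(ed))^{1/4}/\sqrt n\big)$ on every distribution in every norm on $\R^d$.

\subsection{Known Covariance -- Proof of Theorem~\ref{thm:known}}

Write $\Gamma=BB^\top$, where $B$ has $r$ independent columns, and let $B^+$ be its pseudoinverse. The vectors $Y_i=B^+X_i$ have covariance at most $I$. Call their mean $\nu$. Almost surely $X_1-BY_1=\mu-B\nu$. So for any estimate $\wh\nu$, the estimate $\wh\mu=X_1-BY_1+B\wh\nu$ has error
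\[
\|\wh\mu-\mu\|=\max_{u\in U}\ip u{\wh\nu-\nu},\qquad U=B^\top T .
\]

Take sets $U_j\subset U$ from Theorem~\ref{thm:mm}. Let $j_0$ and $j_1$ be the least integers with $2^{j_0}\ge\log(1/\delta)$ and $2^{j_1}\ge r+\log(1/\delta)$. Define $V_{j_0}=U_{j_0}$, and $V_j=U_j-U_{j-1}$ for $j_0<j\le j_1$. Let $V_{j_1+1}$ be a $1/2$-net of the unit sphere of $\R^r$ with at most $5^r$ points. In each case $\log|V_j|\le2^{j+1}$.

For $v\in V_j$, let $M_j(v)$ be the median of the bucket means of $\ip v{Y_i}$, using $K_j=2^j+1\le n$ buckets of size $\lfloor n/K_j\rfloor$. Put $\tau_j=4e^4\sqrt{2^j/n}$. By Chebyshev's inequality, each bucket mean is more than $\tau_j\|v\|_2$ from $\ip v\nu$ with probability at most $(2e^4)^{-2}$. Hence
\begin{equation}\label{eq:slab}
|M_j(v)-\ip v\nu|\le\tau_j\|v\|_2
\end{equation}
except with probability $2^{K_j}(2e^4)^{-K_j}\le e^{-4\cdot2^j}$. All of these inequalities hold together except with probability $\sum_{j\ge j_0}e^{-2\cdot2^j}\le2\delta^2\le\delta$.

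Let $\wh\nu$ be the shortest vector that satisfies all the inequalities \eqref{eq:slab} in place of $\nu$, or $0$ if there is none. On the event above, $z=\wh\nu-\nu$ satisfies $|\ip vz|\le2\tau_j\|v\|_2$ for all $v\in V_j$. The net gives $\|z\|_2\le4\tau_{j_1+1}$. For $u\in U$, let $u_j$ be its nearest point in $U_j$, and telescope:
\begin{align*}
\ip uz&=\ip{u_{j_0}}z+\sum_{j_0<j\le j_1}\ip{u_j-u_{j-1}}z+\ip{u-u_{j_1}}z\\
&\le\frac C{\sqrt n}\Big(2^{j_0/2}\sigma(\Gamma)+\sum_{j\ge0}2^{j/2}\dist(u,U_j)\Big).
\end{align*}
The sum is at most $Cw(\Gamma)$ by Theorem~\ref{thm:mm}, and $2^{j_0}\le2\log(1/\delta)$. \qed

\section{Lower Bounds}\label{sec:lb}

\subsection{Arbitrary Estimators -- Proofs of Theorems~\ref{thm:lb} and~\ref{thm:ambient}}

Both theorems follow from one construction. The set systems we use, graphs of codewords with small pairwise intersections, are familiar from Nisan and Wigderson \cite{NW94}.

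Let $q$ be a prime and let $\cC\subset\F_q^r$ be a linear code of dimension $k\ge1$. Suppose that distinct codewords agree in at most $A$ positions, where $A$ is an integer with $1\le A\le r/2$. On the space with basis $\{e_{i,\alpha}:i\in[r],\ \alpha\in\F_q\}$, define
\[
t_f=\sum_{i=1}^re_{i,f_i}\quad(f\in\cC),
\qquad
\|x\|_\cC=\max\Big\{\|x\|_\infty,\ \max_{f\in\cC}|\ip{t_f}x|\Big\}.
\]

\begin{lemma}\label{lem:code}
For every $s>0$ and $n\ge k$ there are distributions $\{D_f\}_{f\in\cC}$ with the following properties in the norm $\|\cdot\|_\cC$.
\begin{enumerate}
\item Each covariance $\Sigma_f=\Sigma(D_f)$ has rank at most $r$, and
\[
\sigma(\Sigma_f)\le s,\qquad w(\Sigma_f)\le s\left(1+2A\sqrt{\frac{\log(er/A)}r}\right).
\]
\item For every estimator $\wh\mu$, possibly randomized, some $f\in\cC$ satisfies
\[
\Pr_{X\sim D_f^n}\left\{\|\wh\mu(X)-\mu(D_f)\|_\cC\ge\frac s6\sqrt{\frac kn}\right\}\ge\frac14 .
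\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=k/(2n)$ and $a=s/\sqrt p$. A draw from $D_f$ equals $0$ with probability $1-p$. Otherwise it equals $ae_{I,f_I}$, where $I$ is uniform in $[r]$. Thus
\[
\mu(D_f)=\frac{ap}r\,t_f,\qquad \Sigma_f\preceq\frac{s^2}r\sum_{i=1}^re_{i,f_i}e_{i,f_i}^\top .
\]

\emph{The parameters.} The rank bound is immediate. The dual ball is the convex hull of the vectors $\pm e_{i,\alpha}$ and $\pm t_{f'}$ for $f'\in\cC$. Each of these has variance at most $a^2p=s^2$ under $D_f$, so $\sigma(\Sigma_f)\le s$.

For the width, let $g_1,\dots,g_r$ be independent standard Gaussians and let $x=\sum_ig_ie_{i,f_i}$. The functional $t_f$ takes the value $\sum_ig_i$ at $x$. Each of the functionals $e_{i,\alpha}$ and $t_{f'}$, for $f'\ne f$, sums at most $A$ of the $g_i$. By Lemma~\ref{lem:gauss},
\[
w(\Sigma_f)\le\frac s{\sqrt r}\,\E\|x\|_\cC
\le\frac s{\sqrt r}\Big(\E\Big|\sum_ig_i\Big|+\E\max_{|S|=A}\sum_{i\in S}|g_i|\Big)
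\le\frac s{\sqrt r}\Big(\sqrt r+2A\sqrt{\log(er/A)}\Big).
\]

\emph{The error.} For distinct $f,f'\in\cC$,
\[
\|\mu(D_f)-\mu(D_{f'})\|_\cC\ge\ip{t_f}{\mu(D_f)-\mu(D_{f'})}\ge\frac{ap}r(r-A)\ge\frac{ap}2 .
\]
So any vector is at distance less than $ap/4$ from at most one of the means.

Choose $f$ uniformly from $\cC$, and then draw $n$ points from $D_f$. The number $N$ of nonzero points has mean $k/2$, so $N<k$ with probability at least $1/2$. Each nonzero point reveals one coordinate of $f$. All codewords consistent with the revealed coordinates give the sample the same likelihood, so the posterior of $f$ is uniform on them. When $N<k$, they form an affine subspace of dimension at least one, and so there are at least two of them. Conditionally on such a sample, the estimator errs by at least $ap/4$ with probability at least $1/2$.

The overall probability of this error is at least $1/4$, and hence it is at least $1/4$ for some fixed $f$. Finally, $ap/4=(s/4)\sqrt{k/(2n)}\ge(s/6)\sqrt{k/n}$.
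\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lb}.} Let $k=\max\{1,\lfloor K_\star/2\rfloor\}$. Since $1\le K_\star\le r$ and $r\ge2$, we have $K_\star/4\le k\le\min\{K_\star,r/2\}$. Choose a prime $q\in[r,2r]$. Let $\cC$ be the Reed--Solomon code of evaluations, at $r$ distinct points of $\F_q$, of the polynomials of degree less than $k$. We may take $A=k$, and the space has dimension $rq\le2r^2$.

The function $A\mapsto A\sqrt{\log(er/A)}$ is increasing on $[1,r]$. By Lemma~\ref{lem:param},
\[
A\sqrt{\frac{\log(er/A)}r}\le K_\star\sqrt{\frac{\log(er/K_\star)}r}\le K_\star\sqrt{\frac\Lambda r}=\frac w\sigma .
\]
Apply Lemma~\ref{lem:code} with $s=\sigma/3$. The widths are at most $(\sigma+2w)/3\le w$, so every $D_f$ lies in $\cD(r,\sigma,w)$. The error is at least
\[
\frac\sigma{18}\sqrt{\frac{K_\star}{4n}}=\frac W{36\sqrt n}. \tag*{$\square$}
\]

\paragraph{Proof of Theorem~\ref{thm:ambient}.} We use a code over a smaller alphabet. Let $A$ be the largest integer with $12A^3\lceil\log A\rceil^2\le d$, so that $A\ge c\,d^{1/3}/(\log d)^{2/3}$. Put $\ell=\lceil\log A\rceil$ and $r=A^2\ell$. Choose a prime $q\in[6A\ell,12A\ell]$, so that $rq\le d$. Let $k=\lfloor(A-1)/\log_2q\rfloor$. For large $d$ we have $k\ge cA/\log d$ and $1\le k\le d$.

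Consider a uniformly random linear map $\F_q^k\to\F_q^r$. The image of a fixed nonzero vector is uniform. It has at least $A$ zero coordinates with probability at most
\[
\binom rAq^{-A}\le\Big(\frac{er}{Aq}\Big)^A\le2^{-A}.
\]
Since $q^k\le2^{A-1}$, some map sends every nonzero vector to a word with fewer than $A$ zeros. This map is injective. Its image $\cC$ is a code of dimension $k$ whose distinct words agree in at most $A\le r/2$ positions.

We have $\log(er/A)\le1+\ell+\log\ell\le2\ell$, and therefore $A\sqrt{\log(er/A)/r}\le\sqrt2$. With $s=1/4$, Lemma~\ref{lem:code} gives distributions of width at most $1$ on which the error is at least
\[
\frac1{24}\sqrt{\frac kn}\ge\frac{c\,d^{1/6}}{(\log d)^{5/6}\sqrt n}.
\]
To reach dimension exactly $d$, add unused coordinates and include them in the term $\|x\|_\infty$. \qed

\medskip
We record three further consequences of Lemma~\ref{lem:code}.
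\begin{enumerate}
\item \emph{The quantity \eqref{eq:rad} cannot be dropped from the earlier bounds.} On our family, $\mathfrak R_n(D_f)\le2\sqrt n\,\E\|X_1\|_\cC=s\sqrt{2k}$. So every estimator has error $\Omega(\mathfrak R_n/\sqrt n)$ on this family, although $\mathfrak R_n/w(\Sigma)$ can be arbitrarily large.
\item \emph{The Gaussian width alone gives no rate of convergence at all.} For $n\ge3$, take a Reed--Solomon code with $k=A=n$ and $r=n^2\lceil\log n\rceil$, and let $s=1/4$. Then $w(\Sigma_f)\le1$, while every estimator errs by $1/24$ with probability at least $1/4$ on some $D_f$.
\item \emph{Theorem~\ref{thm:lb} holds for the supremum norm in sufficiently high dimension.} The norm $\|\cdot\|_\cC$ is a maximum of finitely many functionals, so it embeds isometrically in some $\ell_\infty^N$. The proof uses only the separation of the means, so allowing estimates outside the embedded subspace does not help.
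\end{enumerate}

\subsection{Affine-equivariant Estimators -- Proof of Theorem~\ref{thm:equiv}}

Suppose the data consist of $N<r$ linearly independent vectors $x_1,\dots,x_N$ and $n-N$ copies of $0$. We claim that
\begin{equation}\label{eq:rigid}
\wh\mu=c_N\sum_{i=1}^Nx_i
\end{equation}
for a scalar $c_N$ that does not depend on the vectors. When $x_i=e_i$, the data are preserved by permutations of the first $N$ coordinates and by sign changes of the others. These maps must fix $\wh\mu$, which gives \eqref{eq:rigid}. The general case follows by applying an invertible linear map that sends each $e_i$ to $x_i$.

Let $m=r/4$ and $p=m/n$. We use two distributions, each of the form $(1-p)\delta_0+pQ$ with $Q$ absolutely continuous. Under both, the number $N$ of nonzero points is binomial with mean $m$. By Chebyshev's inequality, $N\in[m/2,3m/2]$ with probability at least $1-4/m\ge4/5$. On this event the nonzero points are almost surely independent, so \eqref{eq:rigid} applies. One of the following two cases must hold.

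\emph{Case 1: with probability at least $2/5$, we have $N\in[m/2,3m/2]$ and $|c_N|\le1/(3n)$.} Let $a=\sigma/\sqrt p$, and let $Q$ be uniform on $[a/2,a]^r$. Each coordinate has variance at most $pa^2=\sigma^2$ and mean $3ap/4$. On the stated event, each coordinate of $\wh\mu$ is at most $(3m/2)\,a/(3n)=ap/2$. The error is at least $ap/4=(\sigma/8)\sqrt{r/n}$.

\emph{Case 2: with probability at least $2/5$, we have $N\in[m/2,3m/2]$ and $|c_N|>1/(3n)$.} Let $b=\sigma\sqrt{nr}/2$ and $\varepsilon=b/(nr)$. Let $Q$ be the law of $V+b\,\xi\,e_J$. Here $V$ is uniform on $[0,\varepsilon]^r$, $\xi$ is Bernoulli with mean $1/m$, $J$ is uniform in $[r]$, and the three are independent. Each coordinate has second moment at most $2p\varepsilon^2+2b^2/(nr)\le\sigma^2$, and its mean lies in $[0,2b/(nr)]$.

Given $N\ge m/2$, some nonzero point has $\xi=1$ with probability at least $1-e^{-1/2}$. All entries of the data are nonnegative. So, on the stated event, the corresponding coordinate of $\wh\mu$ has absolute value at least $b/(3n)$. The error is then at least
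\[
\frac bn\Big(\frac13-\frac2r\Big)\ge\frac b{4n}=\frac\sigma8\sqrt{\frac rn}.
\]
This happens with probability at least $\frac25(1-e^{-1/2})>\frac18$. \qed

\appendix
\section{Auxiliary Results}\label{sec:aux}

In the first two theorems, $U\subset\R^r$ is nonempty and compact, $g$ is a standard Gaussian vector, and $\E\max_{u\in U}\ip ug\le w$.

\begin{theorem}[Sudakov's inequality {\cite{LT91}}]\label{thm:sudakov}
For every $h\ge1$ there is a set $N\subset U$ with $|N|\le e^h$ such that $\dist(u,N)\le Cw/\sqrt h$ for all $u\in U$.
\end{theorem}

\begin{theorem}[Majorizing measure theorem {\cite{Tal14}}]\label{thm:mm}
There are sets $U_j\subset U$, $j\ge0$, with $1\le|U_j|\le2^{2^j}$ and
\[
\sup_{u\in U}\sum_{j\ge0}2^{j/2}\dist(u,U_j)\le Cw.
\]
\end{theorem}

The next statement combines symmetrization, the contraction principle and the bounded differences inequality.

\begin{theorem}[{\cite{LT91,BLM13}}]\label{thm:emp}
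Let $Y_1,\dots,Y_K$ be i.i.d.\ integrable random vectors, and let $\epsilon_1,\dots,\epsilon_K$ be independent uniform signs, independent of the vectors. Let $\chi:\R\to[0,1]$ be $L$-Lipschitz with $\chi(0)=0$, and put $F=\sup_{\|v\|_2=1}\frac1K\sum_b\chi(\ip v{Y_b})$. Then
\[
\E F\le\sup_{\|v\|_2=1}\E\chi(\ip v{Y_1})+\frac{2L}K\,\E\Big\|\sum_b\epsilon_bY_b\Big\|_2,
\]
and $\Pr\{F>\E F+s\}\le e^{-2Ks^2}$ for all $s>0$.
\end{theorem}

We finish with two elementary lemmas.

\begin{lemma}\label{lem:gauss}
If $\Sigma\preceq\Gamma$, then $w(\Sigma)\le w(\Gamma)$. Moreover, for a standard Gaussian $g\in\R^r$ and $A\in[r]$,
\[
\E\max_{|S|=A}\sum_{i\in S}|g_i|\le2A\sqrt{\log(er/A)} .
\]
\end{lemma}

\begin{proof}
An $N(0,\Gamma)$ vector is an $N(0,\Sigma)$ vector plus an independent centered vector, so the first claim is Jensen's inequality. The second quantity is the expected maximum of $M=2^A\binom rA\le(er/A)^{2A}$ centered Gaussians of variance $A$. It is therefore at most $\sqrt{2A\log M}$.
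\end{proof}

\begin{lemma}\label{lem:param}
For $r\ge1$ and $0<\sigma\le w\le\sigma\sqrt r$,
\[
1\le K_\star\le r,\qquad \frac\Lambda2\le\log\frac{er}{K_\star}\le\Lambda,\qquad w\,\phi(r/K_\star)\le\sqrt2\,W .
\]
\end{lemma}

\begin{proof}
Let $x=\sigma\sqrt r/w\ge1$. Then $\Lambda=1+2\log x$, $r/K_\star=x\sqrt\Lambda\ge1$ and $W^2=w^2x/\sqrt\Lambda$. Also $K_\star\ge\sqrt{r/\Lambda}\ge1$, because $\Lambda\le\log(er)\le r$. Next,
\[
\log(er/K_\star)=1+\log x+\tfrac12\log\Lambda,
\]
and $0\le\frac12\log\Lambda\le\frac12(\Lambda-1)=\log x$. This gives the second claim. Finally, $w^2\phi(r/K_\star)^2\le w^2x\sqrt\Lambda/(\Lambda/2)=2W^2$.
\end{proof}

\end{document}
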